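\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathbf b}

\begin{document}
\title[Classical time crystals]{Periodic driving and the existence of classical time crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 82C31, 82C26; Secondary: 60H10, 60K35, 68Q80}

\begin{abstract}
We prove that classical discrete time crystals exist at positive temperature in every dimension, including dimension one. For a lattice of rotors with an arbitrarily weak static coupling, in contact with a Langevin bath at any temperature, we construct a periodic on-site potential under which the lattice oscillates forever at a prescribed multiple of the driving period. The oscillation is stable under small perturbations.
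\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In nonequilibrium statistical mechanics, a periodically driven system with local interactions is called a {\it discrete time crystal} if it can respond forever at a proper multiple of the driving period, and if this response survives small changes of the initial state and of the equations of motion. Friction makes such a response easy to arrange. A heat bath, however, supplies noise along with friction. The noise shifts the phase of the oscillation on arbitrarily large regions, and a time crystal has to repair all of them.

Yao, Nayak, Balents and Zaletel \cite{YNBZ} asked in which dimensions a classical Hamiltonian system coupled to an equilibrium bath can be a time crystal. In the chain of pendula that they studied, the oscillation had a long but finite lifetime at positive temperature. For noisy cellular automata the corresponding question is answered by the theorems of Toom \cite{Toom} and G\'acs \cite{Gacs86}; see \cite{BGHJM}, and see \cite{GM} for coupled map lattices. Machado, Zhuang, Yao and Zaletel \cite{MZYZ} proposed to transfer these theorems to Langevin dynamics at low temperature. They store the states of an automaton in potential wells and switch on interactions that encode its rule. The transfer requires that any $k$ prescribed updates all fail with probability at most $\eps^k$. They gave numerical evidence for this bound and left its proof as an open question.

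We follow their general plan with a different driving protocol, for which we prove the bound. This answers the positive temperature question of \cite{YNBZ} in every dimension. It turns out that neither low temperature nor specially designed interactions are needed: it is enough to drive the on-site potential.

\medskip

Here is the precise setting. Let $\T=\R/2\pi\Z$. At each site $i\in\Z^d$ there is a rotor with angle $q_i\in\T$ and momentum $p_i\in\R$. Nearest neighbors $i\sim j$ interact through a potential $W(q_i-q_j)$. Throughout the paper, $W\colon\T\to\R$ is even, real analytic and not constant. The basic example is the XY coupling $W=-J\cos$, with any $J\neq0$. A {\it drive} of period $\tau$ is a smooth function $U\colon(\R/\tau\Z)\times\T\to\R$. The Langevin equation with friction $\gamma>0$ and temperature $T>0$ is
\begin{equation}\label{eq:langevin}
\begin{aligned}
dq_i&=p_i\,dt,\\
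dp_i&=\bigl(-\partial_qU(t,q_i)+F_i-\gamma p_i\bigr)\,dt+\sqrt{2\gamma T}\,dB_i ,
\end{aligned}
\end{equation}
where $F_i=\sum_{j\sim i}W'(q_j-q_i)$, and the $B_i$ are independent Brownian motions with respect to a filtration $(\cF_t)$. The equation is invariant under all symmetries of the lattice.

\begin{defn}
An {\it $\eta$-solution} is a continuous adapted process which satisfies Eq.~\eqref{eq:langevin} after the following changes at each site $i$.
\begin{itemize}
\item The constants $\gamma,T$ are replaced by constants $\gamma_i,T_i$ with $|\gamma_i-\gamma|\le\eta$ and $|T_i-T|\le\eta$.
\item A progressively measurable force $R_i(t)$ is added to $F_i$, where $\int_t^{t+1}R_i(s)^2\,ds\le\eta^2$ for all $t\geq 0$.
\end{itemize}
It {\it starts near} $q^0\in\T^{\Z^d}$ if $|q_i(0)-q_i^0|\le\eta$ and $|p_i(0)|\le\eta$ for all $i$.
\end{defn}

The forces $R_i$ need not be conservative, local or periodic. In particular, the definition allows small changes of $U$ and $W$. Our main result is the following.

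\begin{bigthm}[Time Crystal Theorem]\label{thm:crystal}
Let $d\ge1$, $m\ge2$, $\gamma>0$, $T>0$ and $W$ be given. There are a drive $U$, of some period $\tau$, and a number $\eta>0$ with the following property. For every $m$-periodic sequence $s=(s_n)_{n\ge0}$ of signs there is a configuration $q^s$ such that every $\eta$-solution which starts near $q^s$ satisfies
\[
s_n\,\EE\cos q_i(n\tau)\ \ge\ \tfrac14\qquad\text{for all } i\in\Z^d,\ n\ge0 .
\]
\end{bigthm}

\begin{bigcor}[Coexistence]\label{cor:coexistence}
For this drive there are $2^m$ distinct translation invariant probability measures $\mu_s$, indexed by the sequences $s$, such that Eq.~\eqref{eq:langevin} carries $\mu_{(s_n)}$ to $\mu_{(s_{n+1})}$ in one period. In particular, the period map on measures has more than one fixed point, and it has an orbit of least period $m$.
\end{bigcor}

Theorem \ref{thm:crystal} rests on a general statement about what a drive can make the lattice compute. To state it we need two definitions.

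\begin{defn}
A random subset $\cB$ of a countable set is {\it $\eps$-bounded} if $\PP(S\subset\cB)\le\eps^{|S|}$ for every finite set $S$.
\end{defn}

This is the error condition of \cite[Eq.~(2)]{MZYZ}.

\begin{defn}
A {\it program} consists of a finite alphabet $A$ with at least two letters, a set of labels $[N]=\{1,\dots,N\}$, and an $\ell$-periodic sequence of instructions, numbered by $n\geq1$. Each instruction gives the new letter of a site, and is of one of two kinds:
\begin{itemize}
\item a {\it rule} $g(a,\bb)$, where $a$ is the old letter of the site and $\bb$ is the multiset of the old letters of its $2d$ neighbors;
\item a {\it toss} $g(a,c)$, where $c\in[N]$ is a random label drawn at the site.
\end{itemize}
\end{defn}

\begin{bigthm}[Simulation Theorem]\label{thm:simulation}
Let $d,\gamma,T,W$ be as above. Fix a program, points $y^0_a\in\T$ for $a\in A$, and $\eps\in(0,1)$. There are a drive of period $\tau$, a number $\eta>0$, times $0=t_0<t_1<\cdots$ with $t_{n+\ell}=t_n+\tau$, and disjoint arcs $J_a\subset(y_a^0-\eps,y_a^0+\eps)$ with midpoints $y_a$ and length greater than $2\eta$, for which the following holds.

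Given letters $a_i(0)$ and an $\eta$-solution which starts near $(y_{a_i(0)})_i$, there are $\cF_{t_n}$-measurable letters $a_i(n)$ and labels $c_i(n)$, and an $\eps$-bounded set $\cB\subset\Z^d\times\Z_{\ge1}$, such that:
\begin{enumerate}
\item If $(i,n)\notin\cB$, then $q_i(t_n)\in J_{a_i(n)}$, and $a_i(n)$ is the result of applying instruction $n$ at the site $i$ to the letters $a_j(n-1)$, using the label $c_i(n)$ in the case of a toss.
\item If instruction $n$ is a toss, $S\subset\Z^d$ is finite and $E\subset[N]^S$, then
\[
\PP\bigl((c_i(n))_{i\in S}\in E\mid\cF_{t_{n-1}}\bigr)\le 2^{|S|}\bigl(|E|/N^{|S|}\bigr)^{1/2}.
\]
\end{enumerate}
\end{bigthm}

There are three difficulties. First, the force through which a rotor senses its neighbors may be far weaker than the noise. We accumulate it over a long time in a well that is driven exactly at the threshold of parametric resonance (\S\ref{sec:reading}). Second, a continuous system cannot make a discrete decision from every initial state in bounded time (cf.\ \cite{Lamport}), and an undecided rotor can leave its neighbors undecided. Here the noise helps: it makes indecision unlikely, whatever has happened before (\S\ref{sec:simulation}). Third, a rotor cannot tell its left neighbor from its right one. The noise helps again, by supplying random names for the sites (\S\ref{sec:crystal}). Apart from standard stochastic calculus, the only result that we quote is G\'acs's theorem, and Theorem \ref{thm:simulation} does not depend on it.

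\begin{rem}
These are existence theorems. The drive is strong, its period is long, and both $U$ and $\eta$ depend on $\gamma$, $T$ and $W$. The configurations $q^s$ encode the initial configurations of G\'acs's automaton. We make no claim about the particular drives studied numerically in \cite{YNBZ} and \cite{MZYZ}.
\end{rem}

\section{Preliminaries}\label{sec:prelim}

\subsection*{Bounded random sets}

\begin{lem}\label{lem:bounded}
Let $\eps\le1$.
\begin{enumerate}
\item A union of $k$ sets, each $\eps$-bounded, is $k\eps^{1/k}$-bounded.
\item Let $\cB\subset Y$ be $\eps$-bounded. Let $(D_x)_{x\in X}$ be subsets of $Y$ with at most $k$ elements each, such that each point of $Y$ lies in at most $k$ of them. Then $\{x: D_x\cap\cB\ne\emptyset\}$ is $k\eps^{1/k}$-bounded.
\item Let $\cB\subset\Z^d\times\Z_{\ge1}$. Suppose that for each $n$ the set $\{i:(i,n)\in\cB\}$ is $\cF_{t_n}$-measurable, and is $\eps$-bounded conditionally on $\cF_{t_{n-1}}$. Then $\cB$ is $\eps$-bounded.
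\end{enumerate}
\end{lem}

\begin{proof}
For (1), assign each point of $S$ to one of the $k$ sets. There are $k^{|S|}$ assignments, and in each of them some set receives at least $|S|/k$ points. For (2), choose a point of $D_x$ for each $x\in S$. There are at most $k^{|S|}$ choices, and each uses at least $|S|/k$ distinct points. Part (3) follows by successive conditioning.
\end{proof}

\subsection*{Constants}
Until the end of \S\ref{sec:simulation} we fix the data of Theorem \ref{thm:simulation}. We always assume that $\eta\le\frac12\min(1,\gamma,T)$. The noise amplitudes $\sigma_i=\sqrt{2\gamma_iT_i}$ then lie between
\[
\sigma_-=\tfrac12\sqrt{2\gamma T}\qquad\text{and}\qquad\sigma_+=2\sqrt{2\gamma T}.
\]
Let $K=2d\sup|W'|$, so that $|F_i|\le K$. Choose $\eps_1>0$ so small that
\begin{equation}\label{eq:eps1}
(4d+2)\bigl(3(3\eps_1)^{1/3}\bigr)^{1/(4d+2)}\le\eps ,
\end{equation}
and set
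\begin{equation}\label{eq:P}
P=2+2K/\gamma+\sigma_+\sqrt{2/(\gamma\eps_1)} .
\end{equation}

\subsection*{Wells}
Given points $y_a\in\T$, put
\[
f(a,\bb)=\sum_{b\in\bb}W'(y_b-y_a).
\]
This is the force on a rotor at $y_a$ whose neighbors are at the points $y_b$, $b\in\bb$.

\begin{lem}\label{lem:wells}
There are distinct points $y_a$, arbitrarily close to the $y_a^0$, such that $f(a,\bb)\ne f(a,\bb')$ whenever $\bb\ne\bb'$.
\end{lem}

\begin{proof}
Since $\bb$ and $\bb'$ have the same size, some letter $b\neq a$ occurs in them with different multiplicities. The difference $f(a,\bb)-f(a,\bb')$ is then a real analytic function on $\T^A$ which is not constant in $y_b$. Its zero set is closed and nowhere dense, and there are only finitely many such differences.
\end{proof}

Fix such points with $|y_a-y_a^0|<\eps/2$, and let $\Delta>0$ be the least of the numbers $|f(a,\bb)-f(a,\bb')|$ with $\bb\neq\bb'$. Choose $r\in(0,\eps/4)$ so that the arcs $J_a=[y_a-2r,y_a+2r]$ are disjoint and
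\begin{equation}\label{eq:r}
4dr\sup|W''|\le\Delta/100 .
\end{equation}
Let $V\colon\T\to\R$ be a smooth function which equals $(q-y_a)^2/2$ on each $J_a$.

\begin{defn}
A rotor is {\it settled at $a$} if $|q-y_a|\le r/4$ and $|p|\le P$.
\end{defn}

\subsection*{A single rotor}
The drive will be a concatenation of stages. We first allow it to be a step function of time, and smooth it at the end. In the next two sections we study one rotor during one stage, which begins at time $0$. Its equation is
\begin{equation}\label{eq:single}
\begin{aligned}
dq&=p\,dt,\qquad dp=(-\partial_qU-\gamma p)\,dt+dH,\\
dH&=(F+R)\,dt+\sigma\,dB ,
\end{aligned}
\end{equation}
where $0<\sigma\le\sigma_+$. A {\it likely event} is an event of probability at least $1-\eps_1$ which is defined by the increments of $B$ during the stage, and which does not depend on $\sigma$, $F$, $R$ or the initial state. Our estimates are pathwise. They hold on the stated likely event, for almost every path on which
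\begin{equation}\label{eq:forces}
|F|\le K\qquad\text{and}\qquad\int|R|\,dt\le1
\end{equation}
over the stage.

\section{Reading}\label{sec:reading}

The first stage of a rule converts the force on a rotor into its position. The rotor must remain near the bottom of its well throughout, because its neighbors are reading it at the same time. Parametric amplification of weak forces is a classical device (see, for instance, \cite{RG}). We need a version in which the gain cancels the friction exactly.

\begin{lem}\label{lem:reading}
There are numbers $L,\kappa>0$, a step function $k$ on $[0,L]$, and a likely event on which the following holds for $U=k(t)V(q)$. If the rotor is settled at $a$ at time $0$, then:
\begin{enumerate}
\item $|q(t)-y_a|\le r$ for $0\le t\le L$;
\item if $|F-f|\le\Delta/100$ on $[0,L]$ for a constant $f$, then
\[
|\kappa(q(L)-y_a)-f|<\Delta/3 .
\]
\end{enumerate}
\end{lem}

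\begin{proof}
Let $\omega$ be large. By the intermediate value theorem there is an $\omega'>\omega$ with
\[
\omega'=\omega e^{\gamma\theta/2},\qquad\text{where}\quad \theta=\frac\pi\omega+\frac\pi{2\omega'} .
\]
As $\omega\to\infty$ we have $\theta\to0$ and $\omega'/\omega\to1$. Let $w$ be the $\theta$-periodic step function which takes the values $\omega,2\omega,\omega'$ on consecutive intervals of lengths $\pi/(2\omega)$, $\pi/(2\omega)$, $\pi/(2\omega')$. Set $k=w^2+\gamma^2/4$.

Let $u,v$ be the solutions of $\ddot z+w^2z=0$ with initial data $(z,\dot z)=(1,0)$ and $(0,1)$. On the three intervals, with $s$ measured from the beginning of each, they are
\[
\begin{array}{c|ccc}
u&\cos\omega s&-\frac12\sin2\omega s&\frac{\omega}{\omega'}\sin\omega's\\[3pt]
\omega v&\sin\omega s&\cos2\omega s&-\cos\omega's .
\end{array}
\]
So the monodromy matrix is diagonal, with entries $\omega/\omega'=e^{-\gamma\theta/2}$ and $\omega'/\omega=e^{\gamma\theta/2}$. It follows that
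\[
\varphi=e^{\gamma t/2}u\qquad\text{and}\qquad\chi=e^{-\gamma t/2}v
\]
are $\theta$-periodic. For large $\omega$ we have $|\varphi|\le2$ and $|\chi|\le1/\omega$. Moreover $\int_0^\theta u\,dt=1/(2\omega)+\omega/\omega'^2$, so the mean of $\varphi$ over a period tends to $1/\pi$.

Put $x=q-y_a$. As long as $q\in J_a$, the function $z=e^{\gamma t/2}x$ satisfies $d\dot z+w^2z\,dt=e^{\gamma t/2}dH$. Variation of constants gives
\begin{equation}\label{eq:variation}
\begin{aligned}
x(t)={}&\varphi(t)\Bigl(e^{-\gamma t}x(0)-\int_0^te^{-\gamma(t-s)}\chi(s)\,dH(s)\Bigr)\\
&+\chi(t)\Bigl(p(0)+\frac\gamma2x(0)+\int_0^t\varphi(s)\,dH(s)\Bigr).
\end{aligned}
\end{equation}
The last integral is undamped, and this is the purpose of the construction.

Choose $L_0\ge1$, independently of $\omega$, so that
\begin{equation}\label{eq:L}
\frac4L\Bigl(P+\gamma r+2+\sigma_+\sqrt{8L/\eps_1}\Bigr)\le\frac\Delta4\qquad\text{for all }L\ge L_0 .
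\end{equation}
For large $\omega$, choose $L\in[L_0,L_0+1]$ congruent to $\pi/(2\omega)$ modulo $\theta$. Then $\varphi(L)=0$, $\chi(L)>0$, and $I:=\int_0^L\varphi\,dt\ge L/4$. By Doob's inequality, the event
\[
\sup_{t\le L}\Bigl|\int_0^t\varphi\,dB\Bigr|\le\sqrt{\frac{8L}{\eps_1}},\qquad
\sup_{t\le L}\Bigl|\int_0^te^{\gamma s}\chi\,dB\Bigr|\le\frac{e^{\gamma L}}{\omega}\sqrt{\frac{2L}{\eps_1}}
\]
is likely. On this event Eq.~\eqref{eq:variation} gives $|x(t)|\le r/2+C/\omega$ up to the first exit from $J_a$, where $C$ does not depend on $\omega$. Fix $\omega$ so large that $C/\omega\le r/2$. Then there is no exit, and (1) follows.

Let $\kappa=1/(\chi(L)I)$. Evaluating Eq.~\eqref{eq:variation} at $L$, we obtain
\[
I\,(\kappa x(L)-f)=p(0)+\frac\gamma2x(0)+\int_0^L\varphi\,(F-f+R)\,dt+\sigma\int_0^L\varphi\,dB .
\]
By Eq.~\eqref{eq:L}, $|\kappa x(L)-f|\le\Delta/4+8\Delta/100<\Delta/3$.
\end{proof}

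The first stage of a toss is simpler. We switch the drive off for a time $\delta\in(0,\eps_1]$, chosen so that
\begin{equation}\label{eq:delta}
\delta\,(P+K+1+2\sigma_+)\le r/2\qquad\text{and}\qquad 8K^2\delta\le\sigma_-^2 .
\end{equation}

\begin{lem}\label{lem:flight}
Let $U=0$. On a likely event, a rotor which is settled at $a$ at time $0$ lies in $J_a$ at time $\delta$.
\end{lem}

\begin{proof}
The event $\sup_{t\le\delta}|B(t)|\le1$ has probability at least $1-\delta$. On it, integration by parts gives $|\int_0^te^{-\gamma(t-s)}dB|\le2$. Hence $|p|\le P+K+1+2\sigma_+$ on $[0,\delta]$, and Eq.~\eqref{eq:delta} applies.
\end{proof}

\section{Writing}\label{sec:writing}

The second stage of each instruction moves the rotor to a well that is prescribed by its current position. Rotors that start at different positions may have to pass one another, which inertia allows. We use a kick followed by a free flight, as is usual in the control of mechanical systems (cf.\ \cite{BT}, \cite{KPS}).

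Let $\Lambda\colon\T\to A$ be a step function. Let $\Gamma\subset\T$ be a nonempty finite union of open arcs which contains the discontinuities of $\Lambda$; we call it the {\it gap}. Choose a smooth function $\psi\colon\T\to\R$ such that
\[
q+\psi(q)\equiv y_{\Lambda(q)}\pmod{2\pi}\qquad\text{for }q\notin\Gamma .
\]
By changing $\psi$ inside $\Gamma$ we arrange that its mean is zero, so that it is the force of a potential on $\T$. For a large parameter $\lambda$, the {\it writing stage} consists of four steps:
\begin{enumerate}
\item[(i)] the force $\lambda^7\psi$ for a time $\lambda^{-4}$;
\item[(ii)] no force for a time $\lambda^{-3}$;
\item[(iii)] the potential $(\lambda^8+\gamma^2/4)V$ for a time $\lambda$;
\item[(iv)] the potential $(\lambda^2+\gamma^2/4)V$ for a time $\lambda$.
\end{enumerate}
Step (iii) catches the rotor. The weaker potential in step (iv) is there for a rotor that was not caught, which must slow down before the next attempt.

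\begin{lem}\label{lem:writing}
For all sufficiently large $\lambda$ there is a likely event on which the following holds. If $q(0)\notin\Gamma$ and $|p(0)|\le\lambda^{5/2}$, then the rotor is settled at $\Lambda(q(0))$ at the end of the writing stage.
\end{lem}

\begin{proof}
Implied constants do not depend on $\lambda$. Suppose that $|B|\le1$ during steps (i) and (ii); the probability of this tends to $1$. Then $p=O(\lambda^3)$ during these steps, so $q$ moves by $O(\lambda^{-1})$ in step (i). Hence
\[
p=\lambda^3\psi(q(0))+O(\lambda^{5/2})
\]
throughout step (ii). Put $a=\Lambda(q(0))$ and $x=q-y_a$. At the end of step (ii) we have $x=O(\lambda^{-1/2})$ and $p=O(\lambda^3)$.

Let $\Omega=\lambda^4$ in step (iii) and $\Omega=\lambda$ in step (iv), and measure time from the beginning of the step. While $q\in J_a$, the complex amplitude $\zeta=p+\gamma x/2+\mathrm i\Omega x$ satisfies $d\zeta=(\mathrm i\Omega-\gamma/2)\zeta\,dt+dH$. Therefore
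\begin{equation}\label{eq:zeta}
|\zeta(t)|\le e^{-\gamma t/2}|\zeta(0)|+2K/\gamma+1+\sigma_+|Y(t)|,
\end{equation}
where $Y(t)=\int_0^te^{(\mathrm i\Omega-\gamma/2)(t-s)}dB(s)$. We have $\EE|Y(t)|^2\le1/\gamma$. Doob's inequality on each unit interval gives $\EE\sup_{t\le\lambda}|Y(t)|^2=O(\lambda)$, uniformly in $\Omega$. So, with probability tending to $1$, we have $|Y|\le\lambda^{3/4}$ throughout both steps. With probability at least $1-\eps_1/2$ we also have $|Y|\le\sqrt{2/(\gamma\eps_1)}$ at the end of step (iv). For large $\lambda$, the conditions imposed on $B$ and $Y$ together define a likely event.

On this event, step (iii) begins with $\zeta=O(\lambda^{7/2})$. By Eq.~\eqref{eq:zeta}, $|x|\le|\zeta|/\Omega=O(\lambda^{-1/2})$, so the rotor stays in $J_a$, and $\zeta=O(\lambda^{3/4})$ at the end of the step. Lowering $\Omega$ does not increase $|\zeta|$. Hence $\zeta=O(\lambda^{3/4})$ and $x=O(\lambda^{-1/4})$ throughout step (iv), and the rotor again stays in $J_a$. At the end, Eqs.~\eqref{eq:zeta} and \eqref{eq:P} give
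\[
|p|\le|\zeta|+\gamma|x|/2\le P-1+o(1).
\]
Thus the rotor is settled at $a$ if $\lambda$ is large.
\end{proof}

\section{The Simulation Theorem}\label{sec:simulation}

Instruction $n$ is carried out in the {\it round} $[t_{n-1},t_n]$. The round consists of a first stage $[t_{n-1},t_n']$ from \S\ref{sec:reading}, followed by a writing stage. It remains to choose, in this order, the functions $\Lambda_n$, the gaps $\Gamma_n$, the parameter $\lambda$, and $\eta$. All choices are $\ell$-periodic in $n$.

\subsection*{Letters and labels}
If instruction $n$ is a rule $g$, the first stage is that of Lemma \ref{lem:reading}. The sets
\[
\{q\in J_a:\ |\kappa(q-y_a)-f(a,\bb)|<\Delta/3\}
\]
are disjoint arcs, possibly empty. We let $\Lambda_n=g(a,\bb)$ on each of them.

If instruction $n$ is a toss $g$, the first stage is that of Lemma \ref{lem:flight}. Divide $\T$ into equal arcs, whose number is a multiple of $N$, and label them cyclically by $[N]$. Write $c(q)$ for the label of $q$. The densities in the family $\mathcal N_\delta$ of the Appendix are uniformly Lipschitz. So, if the arcs are short enough, each label has probability at most $2/N$ under every member of $\mathcal N_\delta$. We let $\Lambda_n(q)=g(a,c(q))$ for $q\in J_a$.

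In both cases we give $\Lambda_n$ a fixed value on the rest of $\T$. Define
\[
a_i(n)=\Lambda_n(q_i(t_n')),\qquad\text{and for a toss}\qquad c_i(n)=c(q_i(t_n')).
\]

\subsection*{Rotors in the gap}
Let $\cB_1=\{(i,n):q_i(t_n')\in\Gamma_n\}$.

\begin{lem}\label{lem:gap}
The gaps can be chosen, independently of $\lambda$ and $\eta$, so that $\cB_1$ is $\eps_1$-bounded.
\end{lem}

\begin{proof}
During the first stage, the force $-\partial_qU+F_i+R_i$ has $L^2$ norm bounded by a constant which does not depend on $\Gamma_n$, $\lambda$ or $\eta$. By Lemma \ref{lem:girsanov},
\[
\PP\bigl(q_i(t_n')\in\Gamma_n\text{ for all }i\in S\mid\cF_{t_{n-1}}\bigr)\le(C|\Gamma_n|)^{|S|/2},
\]
where $|\Gamma_n|$ is the total length of the gap, and $C$ is independent of the same parameters. Choose $|\Gamma_n|\le\eps_1^2/C$ and apply Lemma \ref{lem:bounded}(3).
\end{proof}

\subsection*{Fast rotors}
Let $\cB_2=\{(i,n):|p_i(t_n')|>\lambda^{5/2}\}$.

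\begin{lem}\label{lem:fast}
For all sufficiently large $\lambda$, independently of $\eta$, the set $\cB_2$ is $\eps_1$-bounded.
\end{lem}

\begin{proof}
With $Z_i(t)=\sigma_i\int_0^te^{-\gamma_i(t-s)}dB_i(s)$ we have
\begin{equation}\label{eq:momentum}
p_i(t)=e^{-\gamma_it}p_i(0)+\int_0^te^{-\gamma_i(t-s)}(-\partial_qU+F_i+R_i)\,ds+Z_i(t).
\end{equation}
The on-site force is $O(\lambda^8)$ at all times. It is $O(\lambda^2)$ at all nonnegative times in $[t_n'-\lambda,t_n']$, since these belong to the first stage of round $n$ or to step (iv) of round $n-1$. As $\gamma_i\ge\gamma/2$, it follows that
\[
|p_i(t_n')|\le C\lambda^2+|Z_i(t_n')| ,
\]
whatever the history of the rotor. For large $\lambda$, membership in $\cB_2$ therefore implies $|Z_i(t_n')|>\lambda^2$.

The variables $Z_i(t_n')$ are jointly Gaussian with mean zero, and they are independent for different $i$. For fixed $i$, the covariance between rounds $n$ and $n'$ is at most $2Te^{-\gamma\lambda|n-n'|/2}$. So for large $\lambda$ the covariance matrix of any finite subfamily $S$ has norm at most $4T$, and
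\[
\EE\exp\Bigl(\frac1{16T}\sum_{(i,n)\in S}Z_i(t_n')^2\Bigr)\le2^{|S|/2}.
\]
Markov's inequality gives $\PP(S\subset\cB_2)\le(\sqrt2\,e^{-\lambda^4/(16T)})^{|S|}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simulation}]
Fix the gaps by Lemma \ref{lem:gap}. Then fix $\lambda$ so large that Lemmas \ref{lem:writing} and \ref{lem:fast} apply to all $\ell$ instructions and $\lambda^{5/2}\ge P$. This determines the drive. Let $D$ be the greatest length of a round.

Let $\cB_3$ be the set of $(i,n)$ for which the likely event of one of the two stages of round $n$ fails for $B_i$, or for which
\[
\sup_{t_{n-1}\le t\le t_n}|B_i(t)-B_i(t_{n-1})|>\sqrt{D/\eps_1}.
\]
These events are independent for different $(i,n)$, so $\cB_3$ is $3\eps_1$-bounded.

The rotor at $i$ satisfies Eq.~\eqref{eq:single} with $F=F_i$ and $R=R_i+(\gamma-\gamma_i)p_i$. Suppose that $(i,n)\notin\cB_3$ and that a stage of round $n$ begins with $|p_i|\le\lambda^{5/2}$. Then Eq.~\eqref{eq:momentum}, started at the beginning of the stage, bounds $|p_i|$ during the stage by a constant that does not depend on $\eta$. So we can fix $\eta$ so small that Eq.~\eqref{eq:forces} holds in every such stage. We also require that $\eta\le r/4$ and $8\eta^2\le\sigma_-^2$. In particular, the rotor at $i$ is settled at $a_i(0)$ at time $0$.

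Let $\cB_0=\cB_1\cup\cB_2\cup\cB_3$. By Lemma \ref{lem:writing},
\begin{equation}\label{eq:settled}
(i,n)\notin\cB_0\ \Longrightarrow\ \text{the rotor at $i$ is settled at $a_i(n)$ at time $t_n$.}
\end{equation}
No assumption on earlier rounds or on other sites is needed here. Let $\cB$ be the set of $(i,n)$ such that $(j,n)$ or $(j,n-1)$ lies in $\cB_0$ for $j=i$ or for some $j\sim i$. By Lemma \ref{lem:bounded} and Eq.~\eqref{eq:eps1}, the set $\cB$ is $\eps$-bounded.

Let $(i,n)\notin\cB$. By Eq.~\eqref{eq:settled} we have $q_i(t_n)\in J_{a_i(n)}$. Also, at time $t_{n-1}$ the rotor at $i$ is settled at $a=a_i(n-1)$, and its neighbors are settled at the letters of the multiset $\bb=\{a_j(n-1):j\sim i\}$. For a toss, Lemma \ref{lem:flight} gives $a_i(n)=g(a,c_i(n))$. For a rule, apply Lemma \ref{lem:reading}(1) to $i$ and to each of its neighbors. By Eq.~\eqref{eq:r}, we get $|F_i-f(a,\bb)|\le\Delta/100$ during the first stage. Lemma \ref{lem:reading}(2) now gives $a_i(n)=g(a,\bb)$. This proves (1).

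In the first stage of a toss we have
\[
\int(F_i+R_i)^2\,dt\le2K^2\delta+2\eta^2\le\sigma_-^2/2 .
\]
By Lemma \ref{lem:girsanov}, the probability in (2) is at most
\[
e^{|S|/4}\bigl(|E|\,(2/N)^{|S|}\bigr)^{1/2}.
\]
Since $e^{1/4}<\sqrt2$, this proves (2).

Finally, $U$ is a finite sum of smooth functions of $q$ multiplied by $\tau$-periodic step functions of $t$. Approximate the step functions in $L^2$ by smooth periodic functions. We obtain a smooth drive $\tilde U$ with
\[
\int_t^{t+1}\sup_q|\partial_q\tilde U-\partial_qU|^2\,ds\le\eta^2/4\qquad\text{for all }t .
\]
Every $(\eta/2)$-solution for $\tilde U$ is an $\eta$-solution for $U$. So the theorem holds with $\tilde U$ and $\eta/2$.
\end{proof}

\section{The Time Crystal Theorem}\label{sec:crystal}

\subsection*{G\'acs's automaton}
We use the following result of \cite{Gacs86}; see \cite{Gacs01} for later developments. The faults are required only to be $\eps_0$-bounded, as in \cite{Toom}. They need not be independent.

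\begin{thm}[G\'acs]\label{thm:gacs}
There are a finite set $\Sigma$, maps $G\colon\Sigma^3\to\Sigma$ and $\beta\colon\Sigma\to\{\pm1\}$, configurations $\xi^{+1},\xi^{-1}\in\Sigma^\Z$, and a number $\eps_0>0$ with the following property. Let $X(z,n)$, for $z\in\Z$ and $n\ge0$, be random elements of $\Sigma$ with $X(\cdot,0)=\xi^b$, where $b=\pm1$. Suppose that the set of $(z,n)$ with $n\geq1$ and
\[
X(z,n)\ne G\bigl(X(z-1,n-1),X(z,n-1),X(z+1,n-1)\bigr)
\]
is $\eps_0$-bounded. Then $\PP(\beta(X(z,n))=b)\ge2/3$ for all $z$ and $n$.
\end{thm}

To turn memory into oscillation, we run $m$ copies of the automaton and rotate them at each step. Thus we let $\hat\Sigma=\Sigma^{\Z/m}$, and define $\hat G\colon\hat\Sigma^3\to\hat\Sigma$ by
\[
\hat G(x,y,z)^k=G(x^{k+1},y^{k+1},z^{k+1}),\qquad k\in\Z/m .
\]

\subsection*{A program without orientation}
The map $G$ distinguishes left from right, and a program cannot. We therefore run $\hat G$ along every coordinate line of $\Z^d$, in both directions. Its cells are the directed edges $(i,j)$. The predecessor of $(i,j)$ is $(2i-j,i)$, and its successor is $(j,2j-i)$. The site $i$ stores the state of $(i,j)$ under the name of $j$. Names are drawn afresh in each period, so that damage to them does not last. Random local names are a standard tool in anonymous networks (cf.\ \cite{EPSW}).

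Let $N\ge5^d$. A {\it record} is a triple consisting of a {\it name} in $[N]$, a {\it table} $h\colon[N]\to\hat\Sigma$, and an {\it output} $o\in[-1,1]\cap\frac1d\Z$. Let $A_0$ be the set of records and let $A_1=A_0\times[N]$. Let $A_2$ be the set of pairs consisting of an element of $A_1$ and a multiset of $2d$ elements of $A_1$. The alphabet $A$ is the disjoint union of $A_0$, $A_1$ and $A_2$.

If the sites $i\sim j$ carry records, the {\it state} $x(i,j)\in\hat\Sigma$ is the value of the table of $i$ at the name of $j$. Otherwise we give $x(i,j)$ a fixed default value.

The program has three instructions. In each of them, an input letter of the wrong type is first replaced by a fixed letter of the right type.
\begin{enumerate}
\item The toss $A_0\times[N]\to A_1$ appends the label to the record.
\item The rule $(a,\bb)\mapsto(a,\bb)\in A_2$ appends the letters of the neighbors.
\item The last rule produces a new record at $i$, whose name is the label of $i$. For each $j\sim i$, the value of the new table at the label of $j$ is
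\begin{equation}\label{eq:update}
x'(i,j)=\hat G\bigl(x(2i-j,i),\,x(i,j),\,x(j,2j-i)\bigr).
\end{equation}
The other entries have the default value. The new output is $\frac1{2d}\sum_{j\sim i}\beta(x'(i,j)^0)$.
\end{enumerate}

We must check that the third instruction can be expressed as a rule. Let $D_i$ be the set of sites at graph distance at most $2$ from $i$. Suppose that these sites carried records with distinct names, that they drew distinct labels, and that the first two instructions were carried out correctly on $D_i$. The input at $i$ then lists the record and label of every site of $D_i$. It also tells, in terms of the old names, which sites are adjacent to $i$ and which are adjacent to each neighbor of $i$. Let $j\sim i$. Then:
\begin{itemize}
\item $2i-j$ is the unique neighbor of $i$, other than $j$, whose only common neighbor with $j$ is $i$;
\item $2j-i$ is the unique neighbor of $j$, other than $i$, which is adjacent to no other neighbor of $i$.
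\end{itemize}
So the right side of Eq.~\eqref{eq:update} can be computed from the input. On inputs for which this procedure does not make sense, the rule still uses the label of $i$ as the new name, and returns a fixed table and output.

\begin{proof}[Proof of Theorem \ref{thm:crystal}]
We apply Theorem \ref{thm:simulation} to this program, with $\ell=3$. For a record $a$ with output $o$ we take $y^0_a=\arccos o$; the other points $y_a^0$ are arbitrary. The parameters $N$ and $\eps$ are chosen below. Period $n$ consists of the rounds $3n-2$, $3n-1$ and $3n$, and it ends at $t_{3n}=n\tau$. Write $x_n(i,j)$ for the states determined by the letters $a_i(3n)$.

Given $s$, choose the initial records as follows. The name of $i$ encodes its class modulo $5\Z^d$, so the names are distinct on each $D_i$. The tables are chosen so that
\[
x_0(i,i+e)^k=\xi^{s_k}(i\cdot e)
\]
for each of the $2d$ unit vectors $e$. The outputs are $s_0$. Let $q_i^s=y_{a_i(0)}$, and consider an $\eta$-solution which starts near $q^s$.

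Let $\mathcal C$ be the set of $(i,n)$ such that two sites of $D_i$ draw the same label in period $n$. Let $M$ be the number of sites in a ball of radius $4$. Every finite $S\subset\Z^d$ contains a subset $S'$ with $|S'|\ge|S|/M$ for which the sets $D_i$, $i\in S'$, are disjoint. For independent uniform labels, the probability of a coincidence in each of these sets is at most $(M^2/N)^{|S'|}$. By Theorem \ref{thm:simulation}(2),
\[
\PP\bigl(S\times\{n\}\subset\mathcal C\mid\cF_{(n-1)\tau}\bigr)\le\bigl(2^MM/\sqrt N\bigr)^{|S'|}.
\]
Successive conditioning shows that, for large $N$, the set $\mathcal C$ is $(2^MM/\sqrt N)^{1/M}$-bounded.

Call $(i,n)$ {\it regular} if neither $(i,n)$ nor $(i,n-1)$ lies in $\mathcal C$, and no site of $D_i$ belongs to $\cB$ in any round of periods $n-1$ and $n$. For $n=1$ the conditions on period $0$ are void. Let $\eps'=\min(\eps_0,1/40)$. By Lemma \ref{lem:bounded}, we can choose $N$ large and $\eps\le1/40$ small, depending only on $d$ and $\eps'$, so that the set of pairs which are not regular is $\eps'$-bounded.

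Suppose that $(i,n)$ is regular. At the beginning of period $n$, the sites of $D_i$ carry records whose names are their labels from period $n-1$, or the initial names if $n=1$. These names are distinct, and so are the new labels. All three instructions are carried out correctly on $D_i$. Therefore, for every $j\sim i$,
\begin{equation}\label{eq:regular}
x_n(i,j)=\hat G\bigl(x_{n-1}(2i-j,i),\,x_{n-1}(i,j),\,x_{n-1}(j,2j-i)\bigr),
\end{equation}
and, by the choice of the points $y_a^0$,
\begin{equation}\label{eq:output}
\Bigl|\cos q_i(n\tau)-\frac1{2d}\sum_{j\sim i}\beta\bigl(x_n(i,j)^0\bigr)\Bigr|\le\eps .
\end{equation}

Fix a unit vector $e$, a site $i_0$ with $i_0\cdot e=0$, and $k\in\Z/m$. Put $i_z=i_0+ze$ and
\[
X(z,n)=x_n(i_z,i_{z+1})^{k-n}.
\]
Then $X(\cdot,0)=\xi^{s_k}$. By Eq.~\eqref{eq:regular}, the array $X$ obeys the rule $G$ at $(z,n)$ whenever $(i_z,n)$ is regular. So Theorem \ref{thm:gacs} applies to $X$. For a given $n$, take $k\equiv n$ modulo $m$. We conclude that
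\[
s_n\,\EE\,\beta\bigl(x_n(i,j)^0\bigr)\ge1/3
\]
for every directed edge $(i,j)$. Eq.~\eqref{eq:output} fails with probability at most $\eps'$. Hence, for $n\ge1$,
\[
s_n\,\EE\cos q_i(n\tau)\ge1/3-\eps-2\eps'>1/4 .
\]
For $n=0$ the inequality follows from the choice of the initial outputs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coexistence}]
In Eq.~\eqref{eq:langevin} the force is bounded, uniformly Lipschitz and of finite range. Picard iteration gives a unique solution for every initial state. For fixed Brownian paths, it also shows that the initial data at distance greater than $k$ from $i$ affect $(q_i(t),p_i(t))$ by an amount which tends to zero as $k\to\infty$, uniformly in these data. So the period map is a Feller kernel for the product topology. It commutes with translations.

Start the equation at $(q^s,0)$, and let $m'$ be the least period of $s$. By Eq.~\eqref{eq:momentum}, $\EE\,p_i(t)^2$ is bounded uniformly in $i$ and $t$. The laws at the times $nm'\tau$, together with their translates, therefore form a tight family. Average them over $0\le n<k$ and over translations by $[-k,k]^d\cap\Z^d$, and let $\mu_s$ be a limit point as $k\to\infty$. Then $\mu_s$ is translation invariant, and it is fixed by $m'$ periods of the dynamics. The solution with initial law $\mu_s$ still satisfies the inequalities of Theorem \ref{thm:crystal}.

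Do this for one sequence in each orbit of the shift, and define the other measures of the orbit by applying the period map. The inequalities show that $\mu_s$ determines $s$, so the $2^m$ measures are distinct.
\end{proof}

\section{Appendix: an anti-concentration estimate}

We prove here that forces of bounded strength cannot steer a finite set of rotors into a small target with high probability. The bound does not depend on the initial state.

Consider a rotor which is subject only to friction $\gamma_i$ and noise of amplitude $\sigma_i$. After a time $L>0$, its position is the reduction modulo $2\pi$ of a Gaussian variable with variance
\[
\frac{\sigma_i^2}{\gamma_i^2}\int_0^L(1-e^{-\gamma_is})^2\,ds .
\]
Let $\mathcal N_L$ be the family of these laws on $\T$, for all means, all $\gamma_i\in[\gamma/2,2\gamma]$ and all $\sigma_i\in[\sigma_-,\sigma_+]$. The variances lie in a compact subset of $(0,\infty)$. Hence, for fixed $L$, the densities are uniformly bounded and uniformly Lipschitz.

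\begin{lem}\label{lem:girsanov}
Let $S\subset\Z^d$ be finite. Suppose that on $[t,t+L]$, for each $i\in S$,
\[
dq_i=p_i\,ds,\qquad dp_i=(b_i-\gamma_ip_i)\,ds+\sigma_i\,dB_i ,
\]
where $b_i$ is progressively measurable and $\int_t^{t+L}b_i^2\,ds\le M$ almost surely. Then for every Borel set $E\subset\T^S$,
\[
\PP\bigl((q_i(t+L))_{i\in S}\in E\mid\cF_t\bigr)\le e^{|S|M/(2\sigma_-^2)}\,\sup_\nu\nu(E)^{1/2},
\]
where $\nu$ ranges over products of members of $\mathcal N_L$.
\end{lem}

\begin{proof}
Put
\[
\rho=\exp\sum_{i\in S}\Bigl(-\int_t^{t+L}\frac{b_i}{\sigma_i}\,dB_i-\frac12\int_t^{t+L}\frac{b_i^2}{\sigma_i^2}\,ds\Bigr).
\]
Novikov's condition holds, so Girsanov's theorem applies. Under the measure $\rho\,d\PP$, the processes $B_i+\int b_i/\sigma_i\,ds$, $i\in S$, are independent Brownian motions on $[t,t+L]$. Under this measure, and conditionally on $\cF_t$, the positions $q_i(t+L)$ are therefore independent, with laws in $\mathcal N_L$.

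The variable $\rho^{-1}$ is the terminal value of an exponential martingale of mean one, multiplied by $\exp\sum_i\int b_i^2/\sigma_i^2\,ds$. So $\EE(\rho^{-1}\mid\cF_t)\le e^{|S|M/\sigma_-^2}$. If $\mathbf 1$ denotes the indicator of the event in the statement, the Cauchy--Schwarz inequality gives
\[
\EE(\mathbf 1\mid\cF_t)\le\EE(\mathbf 1\rho\mid\cF_t)^{1/2}\,\EE(\rho^{-1}\mid\cF_t)^{1/2},
\]
which is the required bound.
\end{proof}

\end{document}
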